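\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,color,framed}
\usepackage[margin=1in]{geometry}
\definecolor{shadecolor}{rgb}{0.95,0.95,0.86}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mc}{\mathcal M^{\rm ct}}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\CH}{{\rm CH}}
\newcommand{\BM}{H^{\rm BM}}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Pix}{\mathsf P}
\newcommand{\St}{\mathsf S}

\begin{document}
\title{Products of three elliptic curves and a counterexample\\ to Pixton's conjecture in the Chow ring of $\mathcal M^{\rm ct}_{3,18}$}
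\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit tautological relation of codimension $12$ on the moduli space of genus $3$ curves of compact type with $18$ marked points. It holds modulo rational equivalence, and it is not a consequence of Pixton's $3$-spin relations. Hence Pixton's conjecture for curves of compact type fails, in Chow and in cohomology, in every genus $g\ge3$. The relation comes from cycles with coefficients on the moduli spaces of abelian surfaces and threefolds. The proof is unconditional and uses no computer calculation.
\end{abstract}

{\small\noindent\textbf{Keywords.} Tautological ring; Pixton's relations; curves of compact type; Humbert surfaces; Chow groups.}

\section{Introduction and results}

By the Witten--Kontsevich theorem, the intersection numbers of $\psi$- and $\kappa$-classes on $\Mb_{g,n}$ are governed by the KdV hierarchy. Bertola, Dubrovin and Yang \cite{BDY} expressed all of them in closed form through the two Faber--Zagier series, that is, through the asymptotic expansions of the Airy function and its derivative. This settles the computation of tautological classes in top degree. In the other degrees one asks for all relations among them, and Pixton \cite{Pi} proposed an answer built from the same two series.

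We work over $\mathbb C$, with rational coefficients. Let $\Mc_{g,n}\subset\Mb_{g,n}$ be the locus of curves of compact type, whose dual graph is a tree. The {\it strata algebra} $\St_{g,n}$ is spanned by formal stable trees decorated with $\psi$- and $\kappa$-classes. Its image in $\CH^*(\Mc_{g,n})$ is the tautological ring $R^*(\Mc_{g,n})$. Pixton's relations form an explicit ideal $\Pix_{g,n}\subset\St_{g,n}$, recalled in Sect.\,\ref{pre}. They were proved in cohomology by Pandharipande, Pixton and Zvonkine \cite{PPZ}, and in Chow by Janda \cite{Ja}.

\medskip
\noindent\textbf{Pixton's conjecture for compact type} (\cite{Pi}; see \cite{CLS,Pi2}): {\it The kernel of $\St_{g,n}\to\CH^*(\Mc_{g,n})$ is $\Pix_{g,n}$.}
\medskip

There are parallel conjectures for $\Mb_{g,n}$ and for curves with rational tails, and stronger ones with cohomology in place of Chow. The compact type conjecture is known for $g\le1$ and in a range of small cases, including $\Mc_6$ and $\Mc_7$ \cite{CLS}.

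Let us describe our class. Denote by
\[
\Phi=\sum_{n_1+n_2+n_3=9}c_{\bf n}\,a_1^{n_1}a_2^{n_2}a_3^{n_3}
\]
the unique homogeneous polynomial satisfying
\begin{equation}\label{Phi}
\sum_{i=1}^3\big(a_i\partial_{a_i}^2+2\partial_{a_i}\big)\Phi=0,\qquad \Phi\equiv(a_1a_2a_3)^3\mod(a_1+a_2+a_3).
\end{equation}
Label the markings $1,\dots,9,1',\dots,9'$. Let
\[
\xi_{\bf n}:\Mc_{1,2n_1+1}\times\Mc_{1,2n_2+1}\times\Mc_{1,2n_3+1}\to\Mc_{3,18}
\]
attach three genus one curves, at markings $\bullet$, to a three-pointed rational curve. The first curve carries the first $n_1$ pairs $\{k,k'\}$, the second the next $n_2$, and the third the remaining $n_3$. On the factor carrying $\{k,k'\}$ put $\wp_k=D_{kk'}-D_{k\bullet}-D_{k'\bullet}$, where $D_{ij}$ is the sum of the boundary divisors with $i$ and $j$ on the rational tail.

\begin{definition}
Let $S_9\times S_9$ permute the unprimed and the primed markings. We set
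\begin{equation}\label{defY}
\Y:=\sum_{\tau\in S_9\times S_9}{\rm sgn}(\tau)\;\tau_*\sum_{\bf n}c_{\bf n}\;\xi_{{\bf n}*}(\wp_1\cdots\wp_9)\ \in\ \St^{12}_{3,18}.
\end{equation}
\end{definition}

\begin{shaded}
\begin{theorem}[Main Theorem]\label{main}
The class $\Y$ vanishes in $\CH^{12}(\Mc_{3,18})$ and does not belong to $\Pix_{3,18}$.
\end{theorem}
\end{shaded}
\noindent We prove it in Sect.\,\ref{appl}.

The vanishing comes from the moduli space $\A_3$ of principally polarized abelian threefolds. Let $\V$ be the irreducible local system on $\A_3$ of highest weight $(9,9,0)$. A homogeneous polynomial $P(a_1,a_2,a_3)$ of degree $9$ gives a section of $\V$ over the locus of products of three elliptic curves. This defines a class $\alpha(P)$ in the Chow group with coefficients $\CH^3(\A_3,\V)$, which is a summand of $\CH^{12}$ of the $18$th power of the universal abelian threefold.

\begin{shaded}
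\begin{theorem}\label{A3}
For every homogeneous $P$ of degree $9$ we have $\alpha(P)=0$ in $\CH^3(\A_3,\V)$.
\end{theorem}
\end{shaded}
\noindent The proof, in Sect.\,\ref{three}, compares the locus of products with two loci of threefolds isogenous to products. Relations among Humbert surfaces give a finite linear system for the three families of cycles, and in degree $9$ this system has only the zero solution.

\paragraph{Application to higher genus.} Gluing and forgetful maps propagate the relation.
\begin{corollary}\label{allg}
Pixton's conjecture for $\Mc_{g,n}$ is false, in Chow and in cohomology, for $(g,n)=(3,18)$ and for all $g\ge3$, $n\ge19$.
\end{corollary}

\paragraph{Application to stable curves.} Faber and Pandharipande \cite{FP} conjectured the exactness of
\begin{equation}\label{exact}
R^{*-1}(\Mb_{g-1,n+2})\to R^*(\Mb_{g,n})\to R^*(\Mc_{g,n})\to0 .
\end{equation}
\begin{corollary}\label{stable}
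For $(g,n)=(3,18)$, either the sequence \eqref{exact} is not exact, or Pixton's conjecture is false in the Chow ring of $\Mb_{3,18}$.
\end{corollary}
\noindent We do not decide which alternative holds; see Sect.\,\ref{further}.

\begin{remark}
Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{Q} recently found a relation $Q$ outside Pixton's ideal in the cohomology of $\Mb_{2,14}$. It is expected to be nonzero in Chow. Kong \cite{Ko} glued two copies of $Q$ to get a class on $\Mb_{4,27}$, whose vanishing in Chow is conditional on the Bloch--Beilinson conjecture.
\end{remark}

\begin{remark}
The only earlier unconditional claim in Chow known to us is the preprint \cite{OAI}. It uses Quot schemes of surfaces and treats $\Mb_{g,n}$ with $g=10^{60}$ and $n=3\binom g3$. Its test for non-membership factors through rational tails, so that example also bears on compact type. Our relation has a different origin, and we use no result of \cite{OAI}. Like \cite{OAI}, we test a formal class by discarding some of its graphs, but we discard exactly the trees that are kept there.
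\end{remark}

\begin{remark}
The study of tautological classes as special cycles with coefficients on $\A_g$ goes back to Petersen's work in genus two \cite{Pe}, on which we rely.
\end{remark}

\paragraph{Organization of the paper.} Sect.\,\ref{pre} collects the known results that we need. Sect.\,\ref{humbert} establishes relations among Humbert surfaces modulo rational equivalence. Theorem \ref{A3} is deduced from them in Sect.\,\ref{three}. The Main Theorem and its corollaries are proved in Sect.\,\ref{appl}. Sect.\,\ref{further} contains a numerical check and open questions. The polynomial identities we use are listed in the appendix.

\section{A brief reminder of Pixton's relations and of cycles with coefficients}\label{pre}

\subsection{Pixton's relations}
For $A\in\{0,1\}^n$ and $3d\ge g+\sum A_i$, let $\mathcal R^d_{g,A}\in\St^d_{g,n}$ be the compact type part of the graph sum of \cite{PPZ}. We shall not need its formula. It is equivariant under permutations of the markings, and
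\begin{equation}\label{unit}
\mathcal R^d_{g,(A,0)}=\pi^*\mathcal R^d_{g,A},
\end{equation}
where $\pi$ forgets the last marking. A {\it basic relation} is a class
\begin{equation}\label{basic}
\rho=p_*\Big(\prod_i\psi_i^{b_i}\cdot\mathcal R^d_{g,A}\Big),
\end{equation}
where $p$ forgets $l\ge0$ markings, each having $b_i\ge1$. The {\it weight} of a marking of $\rho$ is $w_i=3b_i+A_i$. The degree of $\rho$ is $r=d+\sum b_i-l$. Summing over the markings that are not forgotten, we get
\begin{equation}\label{weights}
\sum w_i\le 3r-g .
\end{equation}
The class $\rho$ is invariant under the exchange of two markings of equal weight.

The space $\Pix_{g,n}$ is spanned by the classes obtained by gluing along a stable tree, with a basic relation at one vertex and arbitrary classes at the others \cite[Sect.\,3.5]{PPZ}. These spaces are ideals, and they are preserved by pullback and pushforward along gluing and forgetful maps \cite[Prop.\,1]{Pi}.

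\subsection{Chow groups with coefficients}
Let $X\to S$ be a polarized abelian scheme of relative dimension $g$ over a smooth Deligne--Mumford quotient stack. Write $(V,\omega)$ for the standard representation of ${\rm GSp}_{2g}$. Every irreducible representation $M$ of ${\rm PGSp}_{2g}$ is cut out of some ${\rm End}(V)^{\otimes k}$, a twist of $V^{\otimes2k}$, by a combination of permutations and contractions with $\omega$. The same operations act on tensor powers of the relative Chow motive $h^1(X)$ of \cite{DM}, and they satisfy the same relations, up to the Koszul sign rule \cite{OS,An}. This gives groups
\[
\CH^c(S,M)\subset\CH^{c+k}(X^{2k}),
\]
functorial in $M$, with cycle maps to $H^{2c}(S,M)$. All powers are fibre powers. Because of the sign rule, symmetric tensors correspond to alternating cycles.

These groups have pullbacks, proper pushforwards and excision sequences. They are unchanged by an isogeny that multiplies the polarization by a scalar. Suppose that $X$ is isogenous to an orthogonal product. Then the construction extends, compatibly with restriction, to representations of the subgroup preserving the factors. The projectors $\varepsilon_i$ onto the factors lie in $\CH^0(S,{\rm End}\,V)$, so tensors built from them give classes in $\CH^0$.

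\subsection{Humbert surfaces in cohomology}
For $g=2$ let $W=\Lambda^2_0V$, the five-dimensional space of traceless self-adjoint endomorphisms. Let $\HH_j$ be the space of harmonic polynomials of degree $j$ on $W$. It has highest weight $(j,j)$, and it lies in the traceless part of $V^{\otimes2j}$.

An isogeny decomposition $X\sim E_1\times E_2$ gives a unit vector $\zeta=\varepsilon_1-\varepsilon_2\in W$. The projection of $\zeta^{\otimes j}$ to $\HH_j$ is a fixed nonzero multiple of the zonal harmonic
\[
Z_j(y)=|y|^j\,C_j\big(\langle\zeta,y\rangle/|y|\big).
\]
Here $C_j$ is the Gegenbauer polynomial of parameter $3/2$, normalized by $C_j(1)=1$.

Consider two irreducible stacks, both finite over $\A_2$:
\begin{itemize}
\item $\mathbf H_1$ parametrizes ordered pairs $(E_1,E_2)$, with $X=E_1\times E_2$;
\item $\mathbf H_4$ parametrizes $(E_1,E_2,\varphi:E_1[2]\simeq E_2[2])$, with $X=(E_1\times E_2)/{\rm graph}(\varphi)$.
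\end{itemize}
Over $\M_2\subset\A_2$, the second is the stack of curves with a bielliptic involution $\sigma$, which acts on $V$ as $\zeta$. Denote by $h_1(j),h_4(j)\in\CH^1(\A_2,\HH_j)$ the pushforwards of $Z_j$. We use the following published results.

\begin{itemize}
\item[(F1)] (Funke--Millson \cite{FM}; see also \cite{Pe}.) For even $j>0$, the special divisors of discriminant $D$, with their natural coefficients in $\HH_j$, are the Fourier coefficients of an $H^2(\A_2,\HH_j)$-valued cusp form of weight $j+\frac52$ in Kohnen's plus space. In our notation the form begins
\[
h_1(j)\,q+2^j\big(h_4(j)+h_1(j)\big)\,q^4+\cdots .
\]
Indeed, the vectors of discriminant $1$ are the $\zeta$ on $\mathbf H_1$, and those of discriminant $4$ are the $2\zeta$ on $\mathbf H_4\sqcup\mathbf H_1$.
\item[(F2)] (See \cite{KZ}.) This space of cusp forms is zero for $j=2$. It is spanned by $q-56q^4+\cdots$ for $j=4$, and by $q+88q^4+\cdots$ for $j=6$. The coefficient of $q^4$ is $a(2)-2^{j+1}$, where $a(2)=-24,\,216$ for the normalized level one cusp forms of weights $12$ and $16$.
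\item[(F3)] (Petersen \cite{Pe}.) For even $j\ge4$, the class $h_1(j)$ is nonzero in $H^2(\A_2,\HH_j)$.
\item[(F4)] (Canning--Larson \cite{CL}, with \cite{Be}.) The cycle class maps of $\Mb_{2,4}$ and $\Mb_{1,6}$ are isomorphisms. For $n\le10$ and any stack $T$ as above, every Chow class on $\M_{1,n}\times T$ is pulled back from $T$.
\end{itemize}

\section{Humbert surfaces modulo rational equivalence}\label{humbert}

Let $\mathcal P$ be the moduli stack of abelian surfaces $(A,L)$ with a polarization of type $(1,2)$. Write $K(L)\simeq(\mathbb Z/2)^2$ for the kernel of the polarization. We need two irreducible stacks, finite over $\mathcal P$:
\begin{itemize}
\item $\mathbf K_1$ parametrizes $(E_1,E_2)$, with $A=E_1\times E_2$ polarized in degrees $2$ and $1$;
\item $\mathbf K_4$ parametrizes $(E_1,E_2,p_1,p_2)$ with $p_i\in E_i$ of order $2$. Here $A=(E_1\times E_2)/\langle(p_1,p_2)\rangle$, and $L$ descends from twice the product polarization.
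\end{itemize}
Denote by $k_1(j),k_4(j)\in\CH^1(\mathcal P,\HH_j)$ the pushforwards of $Z_j$.

\begin{proposition}\label{genus2}
The following equalities hold in the Chow groups:
\begin{align}
&h_1(2)=h_4(2)=0,\qquad h_4(0)=6\,h_1(0),\quad h_4(4)=-\tfrac92\,h_1(4),\quad h_4(6)=\tfrac38\,h_1(6),\label{hrel}\\
&k_1(1)=0,\qquad k_4(0)=9\,k_1(0),\quad k_4(2)=-6\,k_1(2),\quad k_4(4)=-\tfrac32\,k_1(4).\label{krel}
\end{align}
\end{proposition}

We begin with three lemmas. Let $C\to S$ be a smooth family of curves of genus $1$ or $2$, with a hyperelliptic involution $\iota$ and a fixed section $o$. The {\it traceless part} of a cycle on $C^k$ is obtained by applying $\prod_i(1-\iota_i)/2$, which cuts out $h^1(C)^{\otimes k}$, and then the projector onto traceless tensors.

\begin{lemma}\label{diag}
Suppose that a cycle on $C^k$ is supported where two of the points are equal or conjugate, or where one of them is fixed by $\iota$. Then its traceless part is zero.
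\end{lemma}
\begin{proof}
For fixed points this is clear. Conjugate points reduce to equal points by applying $\iota$. So consider $\Delta_*z$, with $z$ a class on $C\times_SC^{k-2}$. Its projection to $h^1\otimes h^1$ in the first two factors depends only on the part of $z$ that is $\iota$-invariant in the first factor. By the projective bundle formula for $C/\iota$, that part is $z_0+o\cdot z_1$, with $z_0,z_1$ pulled back from $C^{k-2}$. Now $\Delta_*o=o\times o$ projects to zero, and $\Delta$ projects to the invariant tensor. The traceless projector kills the latter.
\end{proof}

\begin{lemma}\label{ell}
Let $E$ be the universal elliptic curve over $\M_{1,1}$ and $1\le k\le6$, or over the stack $Y_0(2)$ and $1\le k\le4$. For any $T$, the traceless part of $\CH_*(E^k\times T)$ vanishes.
\end{lemma}
\begin{proof}
For odd $k$, the automorphism $-1$ acts on this part both trivially and by $-1$. Let $k$ be even. By Lemma \ref{diag} we may remove the loci listed there. It then suffices to show that the involutions $\iota_i$ act trivially on the Chow groups. Over $\M_{1,1}$ this follows from (F4).

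Over $Y_0(2)$ use the equation $y^2=x(ax^2+bx+c)$. The space of coefficients is a $\mathbb G_m^2$-torsor over $Y_0(2)$. Passing to a $\mathbb G_m$-torsor divides the Chow groups by the image of a nilpotent operator, so it does not affect the vanishing of an isotypic part. For $k=2$ the total space is open in an affine space, with coordinates $x_1,x_2,y_1,y_2,a$, and we are done.

For $k=4$ the total space is open in the cone over the bundle of smooth quadric surfaces
\[
\sum_{i=1}^4\frac{y_i^2}{x_i\prod_{l\ne i}(x_i-x_l)}=0
\]
over the space of distinct nonzero $x_i$. The Chow group of this bundle is the sum of two copies of that of the base and one copy of that of the double cover parametrizing the rulings. The $\iota_i$ act through the deck involution of the cover. The cover is $z^2=x_1x_2x_3x_4$, which is open in a torus. Hence all its classes come from $T$ and are invariant.
\end{proof}

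Let $\mathcal N$ be the stack of pairs $(X,\eta)$, with $X\in\A_2$ and $\eta$ a point of order $2$. For even $j$ define $b(j),b'(j),c(j)\in\CH^1(\mathcal N,\HH_j)$ as the pushforwards of $Z_j$ from the following irreducible stacks:
\[
b:\ \mathbf H_1\text{ with }\eta\in E_1;\qquad b':\ \mathbf H_1\text{ with }\eta\notin E_1\cup E_2;\qquad c:\ \mathbf H_4\text{ with }\eta\in E_1\cap E_2 .
\]
Over $\M_2$, the last condition says that $\sigma$ exchanges the two Weierstrass points whose difference is $\eta$.

\begin{lemma}\label{kummer}
The classes $h_4(2),h_4(4),h_4(6)$ and $c(4)$ restrict to zero over $\M_2$.
\end{lemma}
\begin{proof}
Let $B=\M_{0,6}$, and let $C:y^2=F(x)$ be the family of genus two curves over $B$, with $0$ and $\infty$ among the branch points. Let $\eta$ be the difference of the Weierstrass points over $0$ and $\infty$. Then $B$ is finite and surjective over $\M_2$ and over its preimage in $\mathcal N$.

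In $\PP^2={\rm Sym}^2\PP^1$, the divisors containing a given branch point form a line. No three of these six lines are concurrent. Let $R_F$ be their product, and let $q=\{0,\infty\}$, which is one of its nodes. The double plane $\Sigma:w^2=R_F$ is the quotient of $C\times C$ by the exchange of the factors and by $\iota\times\iota$. The involution $w\mapsto-w$ is induced by $\iota\times1$.

For $h_4(j)$ put $r=3$ and let $\ell$ range over all lines. For $c(4)$ put $r=2$, $j=4$, and let $\ell$ range over the lines through $q$. In both cases $j\le2r+1$. Let $\mathcal T$ be the variety of tuples $(\ell,Q_1,\dots,Q_j)$ with distinct $Q_k\in\ell\setminus\{q\}$. Let $\mathcal F\to\mathcal T$ be the vector bundle of sextic forms $f$ on $\ell$, required to vanish doubly at $q$ if $r=2$. It has rank $2r+1$. Define a finite cover $\mathcal U\to\mathcal F$ by
\[
w_k^2=f(Q_k),\qquad w_k\in\mathcal O(3)|_{Q_k},\quad k=1,\dots,j .
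\]
Since $j\le2r+1$, the values $f(Q_k)$ can be prescribed freely. So $\mathcal U$ is an affine bundle over the vector bundle of the $w_k$ on $\mathcal T$. Consequently the sign changes of the $w_k$ act trivially on $\CH_*(\mathcal U)$.

Let $\mathcal S\subset\mathcal U$ be the subvariety where $f=u^2$ and $w_k=u(Q_k)$ for a cubic form $u$. It has codimension $r$. Let $\Pi$ be the projector onto the part that is odd in every $w_k$. Then $\Pi[\mathcal S]=0$.

Apply to this equality the Gysin pullback along the morphism of smooth varieties
\[
B\times\mathcal T\to\mathcal F,\qquad f=R_F|_\ell .
\]
The preimage of $\mathcal U$ is a closed subset of the open set $U\subset\Sigma^j$ where the $Q_k$ are distinct and different from $q$. The preimage of $\mathcal S$ is the disjoint union of two closed pieces.

On the first piece, $\ell$ is one of the six lines and all $w_k$ vanish. Its contribution is killed by $\Pi$.

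On the second piece, $R_F|_\ell$ is a nonzero square. Then $\ell$ passes through three nodes, which divide the branch points into three pairs. Thus $\ell$ is the pencil of orbits of an involution of $\PP^1$, and this involution lifts to two bielliptic involutions $\sigma$ and $\iota\sigma$. The two curves $w=\pm u$ in $\Sigma$ are the images of their graphs. Such pairs $(F,\ell)$ form a surface in a space of dimension $r+2$. So this piece has the expected codimension $r$, and each of its components occurs with positive multiplicity.

Pull back to $(C\times C)^j$. We obtain a positive combination of cycles $({\rm graph}\,\sigma)^j$, lying over bielliptic divisors in $B$, whose odd part vanishes over $U$. The complement of $U$ is contained in the loci of Lemma \ref{diag}. By excision, the projection of this combination to $\CH^1(B,\HH_j)$ is zero. Each term projects to the same nonzero multiple of $Z_j$; the sign of $\zeta$ is irrelevant because $j$ is even. Pushing forward from $B$, we find that a nonzero multiple of $h_4(j)$, respectively $c(4)$, vanishes over $\M_2$.
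\end{proof}

\noindent{\bf Proof of Proposition \ref{genus2}.}
The restriction of $\HH_j$ to ${\rm SL}_2\times{\rm SL}_2$ is $\bigoplus_{k=0}^j{\rm Sym}^k\boxtimes{\rm Sym}^k$. By Lemma \ref{ell}, $\CH^0(\mathbf H_1,\HH_j)=\Q Z_j$ for $j\le6$. For $j=4$ the same holds on the stacks $Y_0(2)\times\M_{1,1}$ and $Y_0(2)^2$ that define $b$ and $b'$. Lemma \ref{kummer} and excision therefore give
\begin{equation}\label{span}
h_4(j)\in\Q\,h_1(j)\quad(j=2,4,6),\qquad c(4)=x\,b(4)+y\,b'(4)\quad\text{for some }x,y\in\Q .
\end{equation}

\smallskip
\noindent{\it The relations \eqref{hrel}.} For $j=4,6$, the constant in \eqref{span} can be read off in cohomology, by (F3). By (F1) and (F2) it equals $-\frac{56}{16}-1=-\frac92$ and $\frac{88}{64}-1=\frac38$, respectively.

For $j=0$, recall that Igusa's forms $\chi_{10}$ and $\chi_{35}$ have divisors $2H_1$ and $H_1+H_4$ on the Siegel space, where $H_D$ is the Humbert surface of discriminant $D$ \cite{vdG}. Each $\mathbf H_D$ covers $H_D$ twice. Hence $h_1(0)=10\lambda_1$ and $h_4(0)=60\lambda_1$.

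For $j=2$, the class $h_1(2)$ is homologically trivial by (F1) and (F2). Since $\HH_2\subset\Lambda^2V\otimes\Lambda^2V$, we may regard it as a class on $X^2$. The map $(p_1-p_2,\,p_3-p_4):\Mc_{2,4}\to X^2$ is proper and surjective, so pullback along it is injective. The cycle class map of $\Mc_{2,4}$ is also injective. Indeed, the closure of a homologically trivial cycle is homologous to a class pushed forward from $\Mb_{1,6}$, and (F4) applies. Thus $h_1(2)=0$, and then $h_4(2)=0$ by \eqref{span}.

\smallskip
\noindent{\it The relation $k_1(1)=0$.} On a finite cover of $\mathcal P$, represent the polarization by a symmetric rigidified line bundle $L$. Let $G$ be its direct image, of rank $2$. The base locus of the pencils $|L|$ is the zero locus of a section of $L\otimes G^\vee$. By \cite[Sect.\,10.1]{BL}, it consists of torsion sections and, over the image of $\mathbf K_1$, of curves $E_1\times\{\text{torsion point}\}$. It thus has pure codimension $2$. Its class, a positive combination of these components, is
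\[
L^2-L\,c_1(G)+c_2(G).
\]
This class projects to zero in the summand $W$ of $h^2(A)$, and so do the torsion sections. Each vertical curve projects to the traceless part $-\zeta/2$ of $\varepsilon_2$. Pushing forward to $\mathcal P$ gives $k_1(1)=0$.

\smallskip
\noindent{\it The remaining relations \eqref{krel}.} Let $\pi_1:\mathcal N\to\A_2$ forget $\eta$. Let $\pi_2:\mathcal N\to\mathcal P$ send $(X,\eta)$ to the \'etale double cover of $X$ defined by $\eta$. Both maps are finite and \'etale. The fibre of $\pi_2$ over $A$ consists of the quotients of $A$ by the three subgroups of order $2$ in $K(L)$.

Over $\mathbf K_1$, these three quotients are products with $\eta$ in the first factor. Over $\mathbf K_4$, one quotient is $E_1/p_1\times E_2/p_2$, with $\eta$ in neither factor. The other two are $(E_1\times E_2)/{\rm graph}(\varphi)$ with $\varphi(p_1)=p_2$, and $\eta$ is the common image of $p_1$ and $p_2$. So for even $j$,
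\begin{gather*}
\pi_1^*h_1=2b+b',\qquad \pi_{1*}b=3h_1,\qquad \pi_{1*}b'=9h_1,\qquad \pi_{1*}c=3h_4,\\
\pi_2^*k_1=b,\qquad \pi_2^*k_4=b'+c,\qquad \pi_{2*}b=3k_1,\qquad \pi_{2*}b'=k_4,\qquad \pi_{2*}c=2k_4 .
\end{gather*}

Let $j=0$. The ten components of $H_1$ at level two are the divisors of the ten even theta constants, so they have the same rational class. For a given $\eta$, four of them have $\eta$ in a factor and six do not, and the latter are counted twice in $b'$. Thus $b'=3b$, and $k_4=9k_1$.

Let $j=2$. Then $0=\pi_{2*}\pi_1^*h_1=6k_1+k_4$.

Let $j=4$, so that $h_1\ne0$ and $h_4=-\frac92h_1$. Applying $\pi_{1*}$ and $\pi_{2*}$ to \eqref{span} gives
\[
x+3y=-\tfrac92,\qquad (2-y)\,k_4=3x\,k_1 .
\]
We also have $\pi_{1*}\pi_2^*k_1=3h_1\neq0$ and $\pi_{1*}\pi_2^*k_4=9h_1+3h_4=-\frac92h_1$. If $y=2$, the second equation gives $x=0$, contradicting the first. So $k_4$ is a multiple of $k_1$, and applying $\pi_{1*}\pi_2^*$ shows that the factor is $-\frac32$.\hfill$\Box$

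\section{Products of three elliptic curves}\label{three}

Now let $g=3$. Realize $\V$ as the space of polynomial functions of bidegree $(9,9)$ on
\[
\{(e,f)\in V\times V:\ \omega(e,f)=0\}
\]
that are invariant under ${\rm SL}_2$ acting on the pair $(e,f)$. For an orthogonal decomposition $V=V_1\oplus V_2\oplus V_3$ into planes, put $a_i=\omega(\varepsilon_ie,f)$. Then $a_1+a_2+a_3=0$, and the ${\rm SL}_2^3$-invariants of $\V$ are the polynomials of degree $9$ in the $a_i$.

Consider three stacks of threefolds isogenous to $E_1\times E_2\times E_3$, all finite over $\A_3$:
\begin{itemize}
\item $\mathbf A=\mathbf H_1\times\A_1=\A_1^3$;
\item $\mathbf B=\mathbf H_4\times\A_1$, where $E_1$ and $E_2$ are glued along their $2$-torsion;
\item $\mathbf C$, the stack of $(E_1,E_2,E_3,\Lambda)$, where $\Lambda\subset\prod E_i[2]$ is a Lagrangian subgroup meeting each $E_i$ trivially. The threefold is $(\prod E_i)/\Lambda$.
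\end{itemize}
Pushing forward a polynomial $P$ of degree $9$ from these stacks defines classes
\[
\alpha(P),\ \beta(P),\ \gamma(P)\in\CH^3(\A_3,\V).
\]
The linear maps $\alpha$ and $\gamma$ are invariant under all permutations of the $a_i$. The map $\beta$ is invariant under $a_1\leftrightarrow a_2$. Put
\[
P_j=a_3^9\,C_j\Big(\frac{a_1-a_2}{a_3}\Big),\qquad P_j'=a_1^9\,C_j\Big(\frac{a_2-a_3}{a_1}\Big).
\]

\begin{lemma}\label{system}
We have
\begin{align}
&\alpha(P_2)=\beta(P_2)=0,\qquad\beta(P_0)=6\alpha(P_0),\quad\beta(P_4)=-\tfrac92\alpha(P_4),\quad\beta(P_6)=\tfrac38\alpha(P_6),\label{sys1}\\
&\beta(P_1')=0,\qquad\gamma(P_0')=9\beta(P_0'),\quad\gamma(P_2')=-6\beta(P_2'),\quad\gamma(P_4')=-\tfrac32\beta(P_4').\label{sys2}
\end{align}
\end{lemma}
\begin{proof}
Suppose that $X\sim A\times E$, with $A$ a surface. Let $y(e,f)\in W$ be the traceless part of $e_A\wedge f_A$. The formula
\begin{equation}\label{embed}
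\HH_j\to\V,\qquad p\mapsto\omega(e_E,f_E)^{9-j}\,p\big(y(e,f)\big)
\end{equation}
defines a map of representations of the group preserving $A$ and $E$. If $A\sim E_1\times E_2$ and $E=E_3$, then with a fixed normalization of $y$ we have $\langle\zeta,y\rangle=a_1-a_2$ and $|y|^2=(a_1+a_2)^2=a_3^2$. The second equality expresses the vanishing of the Pfaffian of $e_A\wedge f_A$. So \eqref{embed} sends $Z_j$ to $P_j$. Pull \eqref{hrel} back to $\A_2\times\A_1$, apply \eqref{embed}, and push forward to $\A_3$. This gives \eqref{sys1}.

Next let $\mathcal E$ be the stack of triples $(E_1,(A,L),\varphi:E_1[2]\simeq K(L))$. It is smooth over $\mathcal P$. Through $X=(E_1\times A)/{\rm graph}(\varphi)$, it is the stack of principally polarized threefolds with an elliptic subgroup of degree $2$, and so it is finite over $\A_3$. Call the elliptic curves on $\mathbf K_1$ and $\mathbf K_4$ now $E_2$ and $E_3$.

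On $\mathbf K_1$ we have $K(L)=E_2[2]$, so $\mathcal E\times_{\mathcal P}\mathbf K_1=\mathbf B$.

We claim that $\mathcal E\times_{\mathcal P}\mathbf K_4=\mathbf C$. Given $\Lambda$, its projection to $E_1[2]$ is onto, because $\Lambda$ is Lagrangian and $\Lambda\cap E_1=0$. The kernel $N$ has order $2$ and is generated by a pair $(p_2,p_3)$ of nonzero points. Then $\Lambda/N$ is the graph of an isomorphism $E_1[2]\simeq N^\perp/N=K(L)$. This construction is reversible, which proves the claim.

Now pull \eqref{krel} back to $\mathcal E$, apply \eqref{embed} with $E=E_1$, and push forward. This gives \eqref{sys2}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{A3}.}
Let $e_2,e_3$ be the elementary symmetric functions of the $a_i$. The symmetric polynomials of degree $9$ have the basis $f_1=e_2^3e_3$, $f_2=e_3^3$. Put $z=\alpha(f_2)$. By \eqref{sym3}, the equation $\alpha(P_2)=0$ says that $\alpha(f_1)=12z$. It remains to show that $z=0$.

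From \eqref{sym3} and \eqref{sys1} we get
\[
\alpha(P_0,P_2,P_4,P_6)=(-35,\,0,\,105,\,-77)\,z,\qquad \beta(P_0,P_2,P_4,P_6)=\big(-210,\,0,\,-\tfrac{945}2,\,-\tfrac{231}8\big)\,z .
\]
Let $M_k=a_3^{9-2k}(a_1a_2)^k$. The triangular system \eqref{gegen} yields
\[
\beta(M_0,M_1,M_2,M_3)=\big(-210,\,-42,\,-\tfrac{81}4,\,-\tfrac{57}8\big)\,z .
\]
By \eqref{sym2}, the equation $\beta(P_1')=0$ gives $\beta(M_4)=-33z$. The other three lines of \eqref{sym2} then give
\[
\beta(P_0',P_2',P_4')=\big(231,\,\tfrac{441}{16},\,-\tfrac{1449}4\big)\,z .
\]
Finally, \eqref{sym3} shows that $3P_0'+8P_2'+P_4'$ has zero average over $S_3$. Since $\gamma$ is $S_3$-invariant, \eqref{sys2} implies
\[
0=\gamma(3P_0'+8P_2'+P_4')=27\beta(P_0')-48\beta(P_2')-\tfrac32\beta(P_4')=\tfrac{43659}8\,z .
\]
Hence $z=0$.\hfill$\Box$

\section{Application to the tautological ring of $\Mc_{3,18}$}\label{appl}

Let $J\to\Mc_3$ be the universal Jacobian. Consider the proper Abel--Jacobi map
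\[
s:\Mc_{3,18}\to J^{18},\qquad (C,p_k)\mapsto(4p_k-K_C)_k ,
\]
with the usual twist to multidegree zero on reducible curves. Let $\star\subset\Mc_3$ be the stratum of three elliptic tails attached to a rational curve.

\subsection{The class $\Y$ is a relation}

\begin{proposition}\label{vanish}
The class $\Y$ vanishes in $\CH^{12}(\Mc_{3,18})$.
\end{proposition}
\begin{proof}
Embed $\V$ in ${\rm Sym}^9V\otimes{\rm Sym}^9V\subset V^{\otimes18}$ as traceless tensors. By Cayley's identity, contraction with $\omega$ acts on polynomials in the $a_i$ as the differential operator in \eqref{Phi}. So $f_2\in\V$ is represented by $\Phi$.

Pull the equality $\alpha(f_2)=0$ back along the Torelli map. The result is $\Phi$ times the refined intersection class, which lies in $\CH_3(\Mc_3\times_{\A_3}\A_1^3)$. This fibre product is covered by three copies of the stack $\M_{1,1}\times\Mc_{1,2}\times\M_{1,1}$ of chains of elliptic curves. By (F4), divisor classes on each copy are multiples of the boundary, which lies over $\star$. So the pullback equals $\mu\,[\star,\Phi]$ for some $\mu\in\Q$, where $[\star,\Phi]$ is the stratum with coefficient $\Phi$. The Torelli map is proper and generically finite, so the refined class pushes forward to a nonzero multiple of $[\A_1^3]$. Thus $\mu\ne0$, and $[\star,\Phi]=0$ in $\CH^{12}(J^{18})$.

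Now pull back along $s$. The preimage of $\star$ is the reduced union of the strata obtained by distributing the markings among the four components. A monomial of $\Phi$ corresponds to the alternation, over $S_9\times S_9$, of a product of nine Poincar\'e divisors. The $k$th divisor belongs to some tail $E_i$ and involves the slots $k$ and $k'$. The $E_i$-coordinate of $4p-K_C$ is $4(p-\bullet)$ if $p$ lies on that tail, and zero otherwise. So the pullback of this divisor vanishes unless both markings lie on that tail, and then it is a fixed nonzero multiple of $\wp_k$. Therefore $s^*[\star,\Phi]$ is a nonzero multiple of \eqref{defY}. This equality holds already on the preimage of $\star$.
\end{proof}

\subsection{The class $\Y$ is not a Pixton relation}

Let $\mathcal Z_n\subset\Mc_{3,n}$ be the closed locus of curves with no component of genus $3$. Given $\mathsf z\in\St_{3,n}$, discard the trees having a vertex of genus $3$. The remaining ones define a class
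\[
\mathsf z^\partial\in\CH_*(\mathcal Z_n).
\]
The operation $\mathsf z\mapsto\mathsf z^\partial$ commutes with multiplication by $\psi$-classes, with forgetful pullback and pushforward, and with attaching rational tails. Indeed, none of these creates or destroys a vertex of genus $3$.

Let $\A^{\rm red}\subset\A_3$ be the image of $\A_2\times\A_1$. We define a map to Borel--Moore homology,
\[
\theta:\CH_{12}(\mathcal Z_{18})\xrightarrow{\ s_*\ }\BM_{24}(J^{18}|_{\mathcal Z_0})\to\BM_6(\mathcal Z_0,V^{\otimes18})\to\BM_6(\A^{\rm red},\V).
\]
The second arrow takes the component with $H_1$ of the fibre in every slot, for the decomposition given by the multiplication maps of $J$. The third is the projection to $\V$, followed by the Torelli pushforward.

\begin{lemma}\label{theta}
We have $\theta(z)=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $s_*z$ is invariant under the exchange of two unprimed slots, or of two primed slots;
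\item[(ii)] $z$ is a pullback under the map forgetting one marking;
\item[(iii)] $z$ is obtained from such a pullback on $\mathcal Z_{17}$ by replacing the new marking with a rational tail carrying two markings.
\end{itemize}
\end{lemma}
\begin{proof}
Case (i) holds because $\theta$ is alternating under $S_9\times S_9$. In case (ii), $s_*z$ is a fibre product with the class of the universal curve in $J$. The relevant component of that class lies in $H^{-1}(\Mc_3,V)=0$. In case (iii), $s_*z$ is a fibre product with the class of the universal curve mapped diagonally to $J^2$. The relevant component lies in $H^0(\Mc_3,V\otimes V)$, which is spanned by the invariant tensor. The projection to $\V$ kills it, since $\V$ is traceless.
\end{proof}

\begin{proposition}\label{kill}
For every $\mathsf z\in\Pix^{12}_{3,18}$ we have $\theta(\mathsf z^\partial)=0$.
\end{proposition}
\begin{proof}
Let $\mathsf z$ be a generator, glued along a tree $\Gamma$. Suppose that $\Gamma$ has no vertex of genus $3$, or that the basic relation sits at a rational vertex. Then $\mathsf z^\partial=0$ already in $\CH_*(\mathcal Z_{18})$, because basic relations hold in Chow.

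So assume that a basic relation $\rho$ as in \eqref{basic} sits at a vertex of genus $3$, to which rational tails are attached. We use induction on the number of markings of $\rho$, and then on $l$.

By Lemma \ref{theta}(i), we may assume that every tail carries exactly one unprimed and one primed marking. Let there be $9-t$ tails. Then $\rho$ has degree $3+t$, and it has $t$ unprimed and $t$ primed legs. Again by (i), we may assume that the unprimed legs have distinct weights, and likewise the primed legs. If all weights of $\rho$ were positive, \eqref{weights} would give
\[
(9-t)+2(1+\dots+t)\le3(3+t)-3,\qquad\text{that is,}\qquad t^2-3t+3\le0 .
\]
This is impossible. So some marking $i$ of $\rho$ has $b_i=A_i=0$.

Let $\pi$ forget $i$, and let $\delta_{ij}$ be the divisor where exactly $i$ and $j$ lie on a rational tail. Use \eqref{unit} and the comparison formula
\[
\psi_j^{b}=\pi^*\psi_j^{b}+\delta_{ij}\,\pi^*\psi_j^{b-1}\qquad(b\ge1).
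\]
The divisors $\delta_{ij}$ are pairwise disjoint. So $\rho^\partial$ is a pullback under $\pi$, plus one term for each $j$ with $b_j\ge1$. The pullback contributes zero, by Lemma \ref{theta}(ii) or (iii). If $j$ is not forgotten by $p$, its term is a basic relation with fewer markings, with a new tail attached. If $j$ is forgotten, its term is a basic relation with $l-1$ forgotten markings, in which $i$ takes the place of $j$. Both contribute zero by induction.
\end{proof}

\begin{proposition}\label{detect}
We have $\theta(\Y^\partial)\ne0$.
\end{proposition}
\begin{proof}
Let $\A^{111}={\rm Sym}^3\A_1\subset\A^{\rm red}$. The group $\BM_6(\A^{111},\V)$ is the space of monodromy invariants, and it has the basis $f_1,f_2$.

By the proof of Proposition \ref{vanish}, $\Y^\partial$ is a nonzero multiple of $s^*\Phi$ on the preimage of $\star$. Its pushforward can be computed on one fibre $C$. In each slot, the composite
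\[
H^1(J(C))\xrightarrow{s^*}H^1(C)\xrightarrow{\cap[C]}H_1(C)\xrightarrow{s_*}H_1(J(C))
\]
is a nonzero multiple of the isomorphism given by the polarization. Hence $\theta(\Y^\partial)$ is a nonzero multiple of the image of $f_2$ under
\begin{equation}\label{incl}
\BM_6(\A^{111},\V)\to\BM_6(\A^{\rm red},\V).
\end{equation}

The finite map $\A_2\times\A_1\to\A^{\rm red}$ identifies $\M_2\times\A_1$ with the complement of $\A^{111}$. Compare the long exact sequences of this open set in the two spaces. They show that the kernel of \eqref{incl} is the pushforward of the kernel of
\begin{equation}\label{gysin}
H^0({\rm Sym}^2\A_1\times\A_1,\V)\to H^2(\A_2\times\A_1,\V).
\end{equation}
The source of \eqref{gysin} has the basis $P_0,P_2,P_4,P_6,P_8$. By \eqref{embed}, $P_j$ maps to a nonzero multiple of $h_1(j)$, in the direct summand $\HH_j$ of $\V$. These summands are pairwise non-isomorphic. The classes $h_1(4),h_1(6),h_1(8)$ are nonzero in cohomology by (F3), and so is $h_1(0)=10\lambda_1$. Thus the kernel of \eqref{gysin} is $\Q P_2$.

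The pushforward to $\A^{111}$ is a multiple of the average over $S_3$. By \eqref{sym3}, the kernel of \eqref{incl} is therefore spanned by $f_1-12f_2$. It does not contain $f_2$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} The vanishing is Proposition \ref{vanish}. Propositions \ref{kill} and \ref{detect} show that $\Y\notin\Pix_{3,18}$.\hfill$\Box$

\subsection{Proofs of the corollaries}

\noindent{\bf Proof of Corollary \ref{allg}.}
A relation in Chow is also a relation in cohomology, so it suffices to treat Chow. If $\mathsf z\in\St_{g,n}$ is a relation outside $\Pix_{g,n}$, then $\pi^*\mathsf z$ is a relation outside $\Pix_{g,n+1}$, because
\[
\pi_*(\psi_{n+1}\,\pi^*\mathsf z)=(2g-2+n)\,\mathsf z .
\]
It remains to treat $g>3$ and $n=19$. Let $\xi:\Mc_{3,19}\times\Mc_{g-3,2}\to\Mc_{g,19}$ glue at the extra marking $\bullet$ of the first factor. Then $\mathsf z=\xi_*(\pi^*\Y\otimes1)$ is a relation. A stable tree has at most one edge of this type, so
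\[
\xi^*\mathsf z=-\psi_\bullet\,\pi^*\Y\otimes1-\pi^*\Y\otimes\psi_\bullet .
\]
Suppose that $\mathsf z\in\Pix_{g,19}$. Taking the part of degree zero on the second factor gives $\psi_\bullet\pi^*\Y\in\Pix_{3,19}$. Pushing forward gives $22\,\Y\in\Pix_{3,18}$, a contradiction.\hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{stable}.}
Regard $\Y$ as a formal class on $\Mb_{3,18}$. If \eqref{exact} is exact, we can add to it graphs that are not trees so as to obtain a relation in $\CH^{12}(\Mb_{3,18})$. The compact type part of this relation is $\Y$, so the relation is not in Pixton's ideal.\hfill$\Box$

\section{Further remarks}\label{further}

The constants of Proposition \ref{genus2} admit a quick check. The equations of Lemma \ref{system} hold with $9$ replaced by any degree $m\ge6$. For $m=6$, with $M_k=a_3^{6-2k}(a_1a_2)^k$ and $z=\alpha(e_3^2)$, the equations \eqref{sys1} alone give
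\[
\alpha(M_0,\dots,M_3)=(5,1,1,-1)\,z,\qquad \beta(M_0,\dots,M_3)=\big(30,\,6,\,-\tfrac94,\,-\tfrac{15}8\big)\,z .
\]
The equations \eqref{sys2} and the symmetry of $\gamma$ then impose two more conditions. Both are satisfied identically in $z$.

By excision, an extension of $\Y$ to $\Mb_{3,18}$ is the pushforward of a cycle of codimension $11$ on $\Mb_{2,20}$. This is exactly the space and the codimension of the non-tautological bielliptic class of Graber and Pandharipande \cite{GP}. We expect that class to occur in the cycle, and the exactness of \eqref{exact} to be what fails in Corollary \ref{stable}. We have not proved this.

Our method does not give a counterexample in Chow of small genus on $\Mb_{g,n}$ or for rational tails. It says nothing about the completeness of the Faber--Zagier relations on $\M_g$.

\appendix
\section{Some useful formul\ae}

With $t^2=1-4u$, the normalized Gegenbauer polynomials are $C_0=1$, $C_1=t$ and
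\[
C_2=1-5u,\qquad C_4=1-14u+42u^2,\qquad C_6=1-27u+198u^2-429u^3 .
\]
For $t=(a_1-a_2)/a_3$ we have $u=a_1a_2/a_3^2$ and $M_k=a_3^9u^k$. Hence
\begin{equation}\label{gegen}
\begin{gathered}
P_0=M_0,\qquad P_2=M_0-5M_1,\qquad P_4=M_0-14M_1+42M_2,\\
P_6=M_0-27M_1+198M_2-429M_3 .
\end{gathered}
\end{equation}

Since $a_1+a_2+a_3=0$, Newton's identities give
\[
\textstyle\sum a_i^3=3e_3,\qquad\sum a_i^6=3e_3^2-2e_2^3,\qquad\sum a_i^9=3f_2-9f_1 .
\]
So the averages of $M_0,M_1,M_2,M_3$ over $S_3$ are $f_2-3f_1$, $f_2-\frac23f_1$, $f_2$, $f_2$. The averages of the $P_j$, which are also those of the $P_j'$, are
\begin{equation}\label{sym3}
\overline{P_0}=f_2-3f_1,\qquad\overline{P_2}=\tfrac13f_1-4f_2,\qquad\overline{P_4}=\tfrac{19}3f_1+29f_2,\qquad\overline{P_6}=15f_1-257f_2 .
\end{equation}

Write $a_1=-a_3x$ and $a_2=-a_3(1-x)$, so that $u=x(1-x)$. The sums $s_n=x^n+(1-x)^n$ satisfy $s_n=s_{n-1}-us_{n-2}$. Let $\equiv$ denote equality after averaging over $a_1\leftrightarrow a_2$. Then
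\begin{equation}\label{sym2}
\begin{aligned}
-2P_1'&\equiv a_3^9\,(2s_8-s_9)&&=M_0-7M_1+13M_2-2M_3-5M_4,\\
-2P_0'&\equiv a_3^9\,s_9&&=M_0-9M_1+27M_2-30M_3+9M_4,\\
-2P_2'&\equiv a_3^9\,(s_9+5us_6)&&=M_0-4M_1-3M_2+15M_3-M_4,\\
-2P_4'&\equiv a_3^9\,(s_9+14us_6+42u^2s_3)&&=M_0+5M_1-15M_2-30M_3-19M_4 .
\end{aligned}
\end{equation}

\begin{thebibliography}{99}
\bibitem{An} G.~Ancona, D\'ecomposition de motifs ab\'eliens, Manuscripta Math. 146 (2015).
\bibitem{Be} P.~Belorousski, Chow rings of moduli spaces of pointed elliptic curves, Ph.D. thesis, University of Chicago, 1998.
\bibitem{BDY} M.~Bertola, B.~Dubrovin, D.~Yang, Correlation functions of the KdV hierarchy and applications to intersection numbers over $\Mb_{g,n}$, Physica D 327 (2016); arXiv:1504.06452.
\bibitem{BL} C.~Birkenhake, H.~Lange, Complex Abelian Varieties, 2nd ed., Springer, 2004.
\bibitem{Q} S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton, J.~Schmitt, A new tautological relation on $\Mb_{2,14}$ in cohomology, arXiv:2611.17536.
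\bibitem{CL} S.~Canning, H.~Larson, On the Chow and cohomology rings of moduli spaces of stable curves, J. Eur. Math. Soc.; arXiv:2208.02357.
\bibitem{CLS} S.~Canning, H.~Larson, J.~Schmitt, The Gorenstein property and Pixton's conjecture for compact type moduli, arXiv:2607.02249.
\bibitem{DM} C.~Deninger, J.~Murre, Motivic decomposition of abelian schemes and the Fourier transform, J. Reine Angew. Math. 422 (1991).
\bibitem{FP} C.~Faber, R.~Pandharipande, Relative maps and tautological classes, J. Eur. Math. Soc. 7 (2005).
\bibitem{FM} J.~Funke, J.~Millson, Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms, Amer. J. Math. 128 (2006).
\bibitem{vdG} G.~van der Geer, On the geometry of a Siegel modular threefold, Math. Ann. 260 (1982).
\bibitem{GP} T.~Graber, R.~Pandharipande, Constructions of nontautological classes on moduli spaces of curves, Michigan Math. J. 51 (2003).
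\bibitem{Ja} F.~Janda, Relations on $\Mb_{g,n}$ via equivariant Gromov--Witten theory of $\PP^1$, Algebr. Geom. 4 (2017).
\bibitem{KZ} W.~Kohnen, D.~Zagier, Values of $L$-series of modular forms at the center of the critical strip, Invent. Math. 64 (1981).
\bibitem{Ko} B.~Kong, A candidate for a new tautological relation on $\Mb_{4,27}$ in Chow, arXiv:2612.25496.
\bibitem{OAI} OpenAI, A high-arity counterexample to Pixton completeness in Chow, preprint, September 2026, github.com/openai/math.
\bibitem{OS} P.~O'Sullivan, Algebraic cycles on an abelian variety, J. Reine Angew. Math. 654 (2011).
\bibitem{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, Relations on $\Mb_{g,n}$ via $3$-spin structures, J. Amer. Math. Soc. 28 (2015).
\bibitem{Pe} D.~Petersen, Tautological rings of spaces of pointed genus two curves of compact type, Compos. Math. 152 (2016).
\bibitem{Pi} A.~Pixton, Conjectural relations in the tautological ring of $\Mb_{g,n}$, arXiv:1207.1918.
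\bibitem{Pi2} A.~Pixton, The tautological ring of $\M_{25}$ is not Gorenstein, arXiv:2609.15949.
\end{thebibliography}
\end{document}
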